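\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{mainprop}[maintheorem]{Proposition}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\renewcommand{\k}{\mathrm{k}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Tame}{Tame}
\DeclareMathOperator{\Tra}{Tra}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Spl}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\ad}{ad}

\title[$\Aut(W_n)$ and $\Symp(\A^{2n})$ are topologically simple]{Topological simplicity of the automorphism groups of Weyl algebras and of symplectic affine spaces}
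\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Over any field of characteristic zero and for every $n\ge 1$, we show that the automorphism group of the $n$-th Weyl algebra and the group of polynomial symplectomorphisms of $\A^{2n}$ have no non-trivial proper closed normal subgroup. The main tool is a non-linear Iwasawa decomposition at a general point at infinity.

Over an algebraically closed field, we also obtain an analogue of Cartan's classification for the closed subgroups of $\Aut(\A^m)$ that contain the translations and a primitive linear group. For connected groups of this kind, Shafarevich's simplicity criterion is valid: the group is topologically simple if and only if its Lie algebra is simple.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $\k$ be a field of characteristic $0$ and let $n\ge 1$. We denote by $W_n$ the $n$-th Weyl algebra, which is the ring of polynomial differential operators on $\A^n$, and by $\Symp(\A^{2n})$ the group of polynomial automorphisms of $\A^{2n}$ that preserve $\omega=\sum dx_i\wedge dy_i$. Both $\Aut(W_n)$ and $\Symp(\A^{2n})$ are ind-groups in the sense of Shafarevich \cite{Sha81} (see Section~\ref{Sec:Notation} for the topology). Belov-Kanel and Kontsevich conjectured that they are isomorphic as abstract groups, although their Lie algebras differ \cite{BK05}; see also \cite{KEY18}. No such isomorphism is used here.

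For $n=1$, the two groups are abstractly isomorphic to the group $\SAut(\A^2)$ of plane automorphisms of Jacobian $1$ \cite{Dix68,ML84}. This group is not simple \cite{Dan74}, but Blanc proved that it is \emph{topologically simple}: its only closed normal subgroups are the trivial one and the whole group \cite{Bla24}. More precisely, he showed that a non-trivial closed normal subgroup of $\SAut(\A^m)$ contains the tame automorphisms of Jacobian $1$, and these form the whole group when $m=2$.

In higher dimension, one has to reach automorphisms which are not given as products of known generators. Two natural approaches fail. Shafarevich \cite{Sha81} proposed to deduce the simplicity of an ind-group from that of its Lie algebra, but a proper closed subgroup of a connected ind-group can have the full Lie algebra \cite{FK18}. For Cremona groups \cite{BZ18}, one contracts a map to its derivative by homotheties, but these do not preserve $\omega$ and do not act on $W_n$.

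Our main result is the following algebraic counterpart of Banyaga's theorem on Hamiltonian diffeomorphisms \cite{Ban78}, together with its quantum version.

\begin{maintheorem}\label{Thm:Simple}
Let $\k$ be a field of characteristic $0$ and let $n\ge 1$. The groups $\Aut(W_n)$ and $\Symp(\A^{2n})$ are topologically simple. The same holds, for the induced topology, for each of their subgroups that contains the tame automorphisms.
\end{maintheorem}

We treat $\SAut(\A^m)$, $m\geq 2$, at the same time, as this case is needed for Theorem~\ref{Thm:Cartan} (see Proposition~\ref{Prop:Simple}). This is the group asked about in \cite{Bla24}. Positive characteristic is not considered in this text.

The key point is that an arbitrary automorphism becomes asymptotically tame near a point that goes to infinity in a general direction. Below, $T_v$ is the translation by $v$, and automorphisms are composed as maps of algebras.

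\begin{mainprop}\label{Prop:Iwasawa}
Let $\GG$ be one of the groups $\Aut(W_n)$, $\Symp(\A^{2n})$, $\SAut(\A^m)$, and let $f\in \GG$. There are a vector $v$ with coordinates in $\k$ and a tame element $\tau\in \GG(\k[t,\frac1t])$ such that
\[h=T_{v/t}\circ f\circ \tau\]
belongs to $\GG(\k[t])$ and $h(0)$ is affine.
\end{mainprop}

The element $\tau$ that we construct is triangular, so this is a non-linear analogue of the Iwasawa decomposition of $\GL_m(\k((t)))$. It differs from the tame approximations of \cite{Ani83,KGEYZ18}, which concern power series at a fixed point and use automorphisms of unbounded degree. Here we obtain one algebraic family, as is needed to pass to the limit in a closed subgroup.

We then show that the two commutative cases are the only ones which occur in a natural class of groups. A subgroup of $\GL(V)$ is \emph{primitive} if it is irreducible and does not permute the summands of a non-trivial direct sum decomposition of $V$. Connected irreducible groups are primitive, and so are many finite groups.

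\begin{maintheorem}\label{Thm:Cartan}
Let $\k$ be algebraically closed of characteristic $0$ and let $m\ge 2$. Let $G\subseteq \Aut(\A^m)$ be a closed subgroup that contains the translations and a primitive subgroup of $\GL_m(\k)$. Exactly one of the following holds:
\begin{enumerate}
\item\label{C1} all elements of $G$ are affine;
\item\label{C2} $G$ contains all tame automorphisms of Jacobian $1$;
\item\label{C3} $m\ge 4$, and there is a constant symplectic form $\omega$ such that $G$ preserves $\omega$ up to scalars and contains all tame symplectomorphisms of $\omega$.
\end{enumerate}
In cases \eqref{C2} and \eqref{C3}, the subgroup $G_1\subseteq G$ preserving the volume form, respectively $\omega$, is topologically simple and lies in every non-trivial closed normal subgroup of $G$.
\end{maintheorem}

The closest earlier result is due to Edo \cite{Edo18}, who showed that a closed subgroup strictly containing the full affine group contains the tame group. Theorem~\ref{Thm:Cartan} restores the criterion of Shafarevich in this setting:

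\begin{maincor}\label{Cor:Shafarevich}
Let $G$ be as in Theorem~\ref{Thm:Cartan}, and assume that $G$ is connected. Then $G$ is topologically simple if and only if $\Lie G$ is simple.
\end{maincor}

\section{Notation and reminders}\label{Sec:Notation}
Until the end of Section~\ref{Sec:Families}, we consider an algebra $A$ and a group $\GG$ of $\k$-automorphisms of $A$, in one of three cases:
\begin{itemize}
\item[(S)] $A=\k[x_1,\ldots,x_n]$ with $n\ge 2$, and $\GG$ consists of the automorphisms of Jacobian $1$.
\item[(H)] $A=\k[x_1,\ldots,x_n,y_1,\ldots,y_n]$ with the Poisson bracket given by
\[[x_i,x_j]=[y_i,y_j]=0,\qquad [y_i,x_j]=\delta_{ij},\]
and $\GG$ consists of the automorphisms preserving the bracket.
\item[(W)] $A=W_n$ is the associative algebra with these generators and relations, the bracket being now the commutator, and $\GG=\Aut(W_n)$.
\end{itemize}
In cases (S) and (H), the map $g\mapsto g^*$ is an anti-isomorphism from $\SAut(\A^n)$, respectively $\Symp(\A^{2n})$, onto $\GG$. For a commutative $\k$-algebra $B$, we write $A_B=A\otimes B$ and define $\GG(B)$ in the same way.

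We denote the generators by $z_1,\ldots,z_m$, where $m=n$ or $m=2n$. The ordered monomials, with the $x_i$ before the $y_i$, form a basis of $A$. This defines the degree of $a\in A$, its part $\sigma(a)$ of highest degree, seen as a commutative polynomial, and its partial derivatives. In cases (H) and (W), we have
\begin{equation}\label{Eq:Bracket}
[a,x_i]=\frac{\partial a}{\partial y_i},\quad [y_i,a]=\frac{\partial a}{\partial x_i},\quad \deg [a,b]\le \deg a+\deg b-2.
\end{equation}
In particular, the partial derivatives are derivations. In these two cases, we say that $a$ and $b$ \emph{commute} if $[a,b]=0$, and write $\ad a=[a,\cdot\,]$.

The group $\GG(B)$ contains the translations $T_v\colon z_i\mapsto z_i+v_i$, for $v\in B^m$, and the linear group, which is $\SL_n(B)$ in case (S) and $\Spl_{2n}(B)$ otherwise. It also contains the following \emph{elementary} automorphisms, which fix the generators not mentioned:
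\[\begin{array}{lll}
\text{(S)} & e_P\colon x_n\mapsto x_n+P, & P\in B[x_1,\ldots,x_{n-1}];\\
\text{(H), (W)} & e_P\colon y_i\mapsto y_i+\partial P/\partial x_i\quad (1\le i\le n), & P\in B[x_1,\ldots,x_n].
\end{array}\]
The linear and elementary automorphisms generate the \emph{tame} subgroup $\Tame(B)\subseteq\GG(B)$, which contains all affine elements of $\GG(B)$. In case (S), $\Tame(\k)$ is the usual group of tame automorphisms of Jacobian $1$. In the other cases, it is the tame group of \cite{BK05}.

For $\varphi\in B[x_1,\ldots,x_{i-1}]$, there is a tame automorphism $E_{i,\varphi}$ that sends $x_i$ to $x_i+\varphi$ and fixes the other $x_j$. In cases (H) and (W), we take $E_{i,\varphi}=\exp(\ad(\varphi y_i))$. It is conjugate to an elementary automorphism by $(x_i,y_i)\mapsto(y_i,-x_i)$.

We embed $\GG$ into $A^m$ by $f\mapsto (f(z_i))_i$. A subset of $\GG$ is closed if, for each $d$, its elements of degree at most $d$ form a Zariski closed subset of the set of elements of $\GG$ of degree at most $d$. Subgroups $G\subseteq \GG$ carry the induced topology. For Theorem~\ref{Thm:Simple}, we only use the following property of a closed subset $N\subseteq G$:
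\begin{equation}\label{Eq:Limit}\tag{$*$}
\begin{array}{c}\text{if $h\in \GG(\k[t])$ satisfies $h(c)\in N$ for all $c\in \k^*$,}\\ \text{and $h(0)\in G$, then $h(0)\in N$.}\end{array}
\end{equation}
The theorem therefore holds for every topology with this property. To produce elements of $\GG(\k[t])$, we use the next observation.

\begin{lemma}\label{Lem:Inverse}
Let $h\in \GG(\k[t,\frac1t])$ be such that $h(z_i)\in A[t]$ for all $i$. If the endomorphism $h(0)$ of $A$ is injective, then $h\in \GG(\k[t])$.
\end{lemma}
\begin{proof}
Otherwise, some $h^{-1}(z_i)$ is equal to $t^{-r}a$, with $r>0$, $a\in A[t]$ and $a(0)\ne 0$. Then $h(a)=t^rz_i$, so $h(0)$ sends $a(0)$ to zero.
\end{proof}

\section{Translations and normal subgroups}
In case (S), the following result is essentially \cite[Theorem 1]{Bla24}. Its proof combines Blanc's degeneration of commutators to translations with a computation from \cite{Lew20}. We check that both work in the three cases.

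\begin{proposition}\label{Prop:Tame}
Let $G$ be a group with $\Tame(\k)\subseteq G\subseteq \GG$. Every non-trivial closed normal subgroup $N$ of $G$ contains $\Tame(\k)$.
\end{proposition}
\begin{proof}
We first find a non-trivial translation in $N$. Let $f\in N\setminus\{\id\}$. If $f$ commutes with all translations, each $f(z_i)-z_i$ is invariant under translations, hence constant, and $f$ is a translation.

Otherwise, choose $w\in \k^m$ such that $g=T_{-sw}fT_{sw}f^{-1}\in \GG(\k[s])$ is not the identity. We have $g(c)\in N$ for all $c\in \k$, and
\[g(z_i)=z_i+\sum_{j\ge 1}s^jq_{ij},\qquad q_{ij}\in A.\]
If all $q_{ij}$ are constant, some $g(c)$ is a non-trivial translation. If not, choose integers $a,b\ge 1$ with $\frac ab=\max\{\frac{\deg q_{ij}}{j}\mid q_{ij}\neq 0\}$. For $v\in \k^m$, put $p=t^{-b}v$ and $h=T_p\, g(t^a)\,T_{-p}$. Then
\[h(z_i)=z_i+\sum_j t^{aj}\,T_p(q_{ij})\in A[t],\qquad h(0)(z_i)=z_i+\sum_{b\deg q_{ij}=aj}\sigma(q_{ij})(v).\]
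For some $i$ the last sum is not empty, and its terms have distinct degrees in $v$. Hence $h(0)$ is a non-trivial translation for a suitable $v$. It lies in $N$ by Lemma~\ref{Lem:Inverse} and \eqref{Eq:Limit}.

The linear group is transitive on non-zero vectors, so $N$ contains all translations. Let $T$ be the translation that adds $1$ to $x_1$. Then $N$ contains $Te_PT^{-1}e_P^{-1}=e_{T(P)-P}$. The map $P\mapsto T(P)-P$ is surjective in characteristic $0$, so $N$ contains all elementary automorphisms. Among these and their conjugates are the transvections, which generate the linear group.
\end{proof}

\section{Families of automorphisms}\label{Sec:Families}
We now prove Proposition~\ref{Prop:Iwasawa}. We expand $f(x_1),\ldots,f(x_n)$ at a point at infinity, and turn them one after the other into formal coordinates, each time subtracting a function of the previous ones. This procedure is in the spirit of cell decomposition in valued fields (see for instance \cite{CL11}). It could be stopped by a critical point. At a generic point, this is excluded by the derivations that move the point.

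\subsection{Formal changes of coordinates}
Let $K$ be a field extension of $\k$. We put
\[\OO=A_K[[t]],\qquad R=\Big\{\sum_{j\ge 0}a_jt^j\in \OO \ \Big|\ \deg a_j\le j \text{ for all }j\Big\}.\]
We give $\OO$ the $t$-adic topology, and the closed subring $R$ the induced topology. Writing $Z_i=tz_i$ and $X_i=tx_i$, the elements of $R$ are the power series in $t,Z_1,\ldots,Z_m$, with ordered monomials. In all three cases, the quotient
\[\bar R=R/tR=K[[Z_1,\ldots,Z_m]]\]
is commutative. For $0\le r\le n$, we consider the commutative subring
\[C_r=K[[t,X_1,\ldots,X_r]]=R\cap K[x_1,\ldots,x_r][[t]].\]
It satisfies $C_r[\frac1t]\cap R=C_r$.

A $K[[t]]$-automorphism $\kappa$ of $\OO$ is \emph{admissible} if $\kappa(R)=R$ and, in cases (H) and (W), it preserves the bracket. There is no condition on the Jacobian in case (S). Admissible automorphisms form a group, which acts on $\OO[\frac1t]=A_K((t))$. As $t\kappa(z_i)\in R$, the reduction of $\kappa$ modulo $t\OO$ is an affine automorphism of $A_K$.

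Conversely, let $\kappa$ be a $K[[t]]$-endomorphism of $\OO$ such that $\kappa(Z_i)\in R$ for all $i$, and whose reduction is invertible. Then $\kappa$ is bijective and $\kappa(R)=R$. Indeed, $\OO$ and $R$ are complete, and $\kappa$ acts bijectively on their graded pieces $t^jA_K$ and $t^j\{a\in A_K\mid \deg a\le j\}$.

The next lemma is a version of the classical inductive proof of the formal Darboux theorem.

\begin{lemma}\label{Lem:Straighten}
Let $1\le r\le n$ and let $u\in R$ satisfy $u\equiv t\ell \pmod{t^2\OO}$, where $\ell$ is a non-zero linear form that does not involve $x_1,\ldots,x_{r-1}$. In cases {\rm(H)} and {\rm(W)}, assume that $u$ commutes with $x_1,\ldots,x_{r-1}$. Then some admissible automorphism fixes $x_1,\ldots,x_{r-1}$ and sends $u$ to $X_r$.
\end{lemma}
\begin{proof}
In cases (H) and (W), $u$ does not involve $y_1,\ldots,y_{r-1}$, by \eqref{Eq:Bracket}. After a linear change of the generators $x_i$ with $i\ge r$ in case (S), or a symplectic linear change of the $x_i,y_i$ with $i\geq r$ in the other cases, we may thus assume that $\ell=x_r$. In case (S), we conclude by taking the inverse of the substitution $x_r\mapsto u/t$.

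In the other cases, suppose that $u/t\equiv x_r+t^ja \pmod{t^{j+1}\OO}$, where $j\ge 1$ and $a\in A_K$. Then $\deg a\le j+1$. Choose $b\in A_K$ of degree at most $j+2$, not involving $y_1,\ldots,y_{r-1}$, with $\partial b/\partial y_r=-a$. By \eqref{Eq:Bracket}, the automorphism $\kappa_j=\exp(t^j\ad b)$ is admissible, fixes $x_1,\ldots,x_{r-1}$, and satisfies $\kappa_j(u/t)\equiv x_r\pmod{t^{j+1}\OO}$. We replace $u$ with $\kappa_j(u)$ and continue. As $\kappa_j\equiv \id$ modulo $t^j\OO$, the products $\kappa_j\cdots\kappa_1$ converge to the required automorphism.
\end{proof}

\subsection{A triangular form}
A $\k$-algebra homomorphism $\psi\colon A\to R[\frac1t]$ is \emph{generic} if there is a set $\DD$ of continuous derivations of the ring $R$, extended to $R[\frac1t]$, such that:
\begin{itemize}
\item[(a)] each $D\in \DD$ satisfies $D(t)=0$, $D(K)\subseteq K$ and $D\circ\psi=0$;
\item[(b)] the only ideals of $\bar R$ stable under $\DD$ are $0$ and $\bar R$.
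\end{itemize}
The derivations need not be $K$-linear, and in case (H) they need not respect the bracket. We say that $\psi$ is \emph{special} if its Jacobian with respect to $x_1,\ldots,x_n$ is a unit of $\OO$ in case (S), and if it preserves the bracket in cases (H) and (W).

If $\psi$ is generic or special and $\kappa$ is admissible, then $\kappa\psi$ has the same property. For genericity, one replaces $\DD$ with $\kappa\DD\kappa^{-1}$.

\begin{lemma}\label{Lem:Triangular}
Let $\psi$ be generic and special. There are an admissible automorphism $\kappa$, integers $\mu_i$ and elements $\varphi_i\in C_{i-1}[\frac1t]$ such that
\[\kappa\psi(x_i)=t^{\mu_i}(x_i+\varphi_i)\qquad\text{for }i=1,\ldots,n.\]
\end{lemma}
\begin{proof}
By induction, we may assume that $\psi(x_i)=t^{\mu_i}(x_i+\varphi_i)$ for $i<r$. We look for an admissible automorphism that fixes $x_1,\ldots,x_{r-1}$ and gives this form to $\psi(x_r)$. Write $C=C_{r-1}$.

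We first show that $C$ is stable under each $D\in \DD$. The ring $C_0=K[[t]]$ is stable, by (a) and continuity. If $C_{i-1}$ is stable and $i<r$, the equality $D\psi(x_i)=0$ gives
\[D(X_i)=-tD(\varphi_i)\in C_{i-1}[\tfrac1t]\cap R=C_{i-1},\]
so $C_i$ is stable.

Next, we have $\psi(x_r)\notin C[\frac1t]$. In case (S), this is because the Jacobian of $\psi$ is not zero. In cases (H) and (W), an element that commutes with $\psi(x_1),\ldots,\psi(x_{r-1})$ commutes successively with $x_1,\ldots,x_{r-1}$, and hence with $C[\frac1t]$. This applies to $\psi(x_r)$ and to $\psi(y_r)$. The claim then follows from $[\psi(y_r),\psi(x_r)]=1$.

Let $\varphi\in C[\frac1t]$ be the sum of the terms of $\psi(x_r)$ that only involve $t,x_1,\ldots,x_{r-1}$. We can write
\[\psi(x_r)=\varphi+t^{\mu_r-1}u,\qquad \mu_r\in\mathbb{Z},\quad u\in R\setminus tR,\]
where no term of $u$ belongs to $C$. In cases (H) and (W), $u$ commutes with $x_1,\ldots,x_{r-1}$. From $D\psi(x_r)=0$, we get
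\[D(u)\in C[\tfrac1t]\cap R=C\qquad\text{for each }D\in\DD.\]

Let $\bar u$ and $\bar C=K[[X_1,\ldots,X_{r-1}]]$ be the images of $u$ and $C$ in $\bar R$. Let $\Delta$ be the $\bar R$-module of derivations of $\bar R$ that vanish on $\bar C$. It is generated by the partial derivatives with respect to the variables $Z_j$ other than $X_1,\ldots,X_{r-1}$. As $\bar u\notin \bar C$ and the characteristic is $0$, the ideal
\[I=\{\delta(\bar u)\mid \delta\in \Delta\}\]
is not zero. For $D\in\DD$ and $\delta\in\Delta$, the derivation $D\delta-\delta D$ belongs to $\Delta$, since $D(\bar C)\subseteq \bar C$. Moreover $\delta D(\bar u)=0$, so
\[D(\delta(\bar u))=(D\delta-\delta D)(\bar u)\in I.\]
By (b), we obtain $I=\bar R$. Hence the linear part of $\bar u$ is not zero.

Since no term of $u$ belongs to $C$, the element $u$ satisfies the hypotheses of Lemma~\ref{Lem:Straighten}. The automorphism given by that lemma fixes $C[\frac1t]$ pointwise and sends $\psi(x_r)$ to $\varphi+t^{\mu_r}x_r$.
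\end{proof}

We now pass from series to Laurent polynomials. We extend $\psi$ linearly over $K[t,\frac1t]$ to a map $A_K[t,\frac1t]\to A_K((t))$.

\begin{proposition}\label{Prop:Formal}
Let $\psi$ be generic and special. There is $\tau\in\Tame(K[t,\frac1t])$ such that the elements $\psi\tau(z_i)$ belong to $\OO$ and define, modulo $t\OO$, an affine automorphism of $A_K$.
\end{proposition}
\begin{proof}
The conclusion is not affected if we compose $\psi$ on the left with a $K[[t]]$-automorphism of $\OO$ whose reduction is affine. By Lemma~\ref{Lem:Triangular}, we may thus assume that $\psi$ is special and that
\[\psi(x_i)=t^{\mu_i}(x_i+\varphi_i),\qquad \varphi_i\in K[x_1,\ldots,x_{i-1}]((t)).\]
The ring $R$ plays no further role. For a Laurent series $\varphi$, we write $\varphi=\varphi^-+\varphi^+$, where $\varphi^+$ is the sum of the terms with a positive power of $t$. Then $\varphi^-$ is a Laurent polynomial.

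For $i=1,\ldots,n$ in this order, we compose $\psi$ on the left with $E_{i,-\varphi_i^+}$. The formula of Section~\ref{Sec:Notation} defines it as an automorphism of $\OO$, which is the identity modulo $t$ and has Jacobian $1$ or preserves the bracket. This operation replaces $\varphi_i$ with $\varphi_i^-$, does not change $\varphi_j$ for $j<i$, and preserves the form of $\psi(x_j)$ for $j>i$. We may therefore assume that all $\varphi_i$ are Laurent polynomials in $t$.

Let $\lambda$ be the diagonal map $x_i\mapsto t^{\mu_i}x_i$, extended by $y_i\mapsto t^{-\mu_i}y_i$ in cases (H) and (W). It belongs to the linear group: in case (S), the Jacobian $t^{\mu_1+\cdots+\mu_n}$ of $\psi$ is a unit of $\OO$, so $\sum\mu_i=0$. The tame automorphism
\[\tau_1=E_{n,\varphi_n}\circ\cdots\circ E_{1,\varphi_1}\circ\lambda\]
agrees with $\psi$ on $K[t,\frac1t][x_1,\ldots,x_n]$, and maps this ring onto itself. Hence $\psi'=\psi\tau_1^{-1}$ fixes all $x_i$. In case (S), we take $\tau=\tau_1^{-1}$.

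In the other cases, $P_i=\psi'(y_i)-y_i$ commutes with all $x_j$, so it lies in $K[x_1,\ldots,x_n]((t))$. The relation $[\psi'(y_i),\psi'(y_j)]=0$ reads $\partial P_j/\partial x_i=\partial P_i/\partial x_j$. Integrating the coefficient of each power of $t$, we find $P\in K[x_1,\ldots,x_n]((t))$ with $P_i=\partial P/\partial x_i$. For $\tau=\tau_1^{-1}e_{-P^-}$, we get
\[\psi\tau(x_i)=x_i,\qquad \psi\tau(y_i)=y_i+\partial P^+/\partial x_i\in y_i+t\OO.\qedhere\]
\end{proof}

\subsection{Closed normal subgroups}
From now on, $K=\k(v_1,\ldots,v_m)$, where the $v_i$ are indeterminates.

\begin{lemma}\label{Lem:Generic}
Let $f$ be any automorphism of the $\k[t,\frac1t]$-algebra $A[t,\frac1t]$, and let $\psi_f$ be the restriction of $T_{v/t}\circ f$ to $A$.
\begin{enumerate}
\item\label{G1} The homomorphism $\psi_f$ has values in $R[\frac1t]$ and is generic.
\item\label{G2} Suppose that $\psi_f$ satisfies the conclusion of Proposition~\ref{Prop:Formal}. Then there are $w\in\k^m$ and $\tau\in \Tame(\k[t,\frac1t])$ such that $h=T_{w/t}f\tau$ sends each $z_i$ into $A[t]$, and $h(0)$ is an affine automorphism.
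\end{enumerate}
\end{lemma}
\begin{proof}
\eqref{G1}: The image of $\psi_f$ lies in the $\k[t,\frac1t]$-algebra generated by the elements $Z_j+v_j$. These are annihilated by the continuous derivations
\[D_i=\frac{\partial}{\partial v_i}-\frac1t\frac{\partial}{\partial z_i},\qquad i=1,\ldots,m,\]
which preserve $R$ and satisfy (a). On $\bar R$, they act as $\partial/\partial v_i-\partial/\partial Z_i$. If a non-zero element of $\bar R$ vanishes at the origin to order $e>0$, its image under some $D_i$ vanishes to order exactly $e-1$. A non-zero stable ideal thus contains a unit, which proves (b).

\eqref{G2}: Write the given tame automorphism as a finite product of linear and elementary ones. There is a non-zero $q\in \k[v]$ such that all factors are defined over $\k[v,\frac1q][t,\frac1t]$, and such that the determinant of the affine reduction is a unit of $\k[v,\frac1q]$. The images of the $z_i$ are Laurent polynomials in $t$ and belong to $\OO$, so they are polynomials in $t$. We then replace $v$ with any $w\in\k^m$ such that $q(w)\ne0$.
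\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Iwasawa}]
For $f\in\GG$, the homomorphism $\psi_f$ is special, and it is generic by Lemma~\ref{Lem:Generic}\eqref{G1}. We apply Proposition~\ref{Prop:Formal}, Lemma~\ref{Lem:Generic}\eqref{G2} and Lemma~\ref{Lem:Inverse}.
\end{proof}

Theorem~\ref{Thm:Simple} consists of cases (H) and (W) of the next statement.

\begin{proposition}\label{Prop:Simple}
In each of the cases {\rm(S)}, {\rm(H)}, {\rm(W)}, every group $G$ with $\Tame(\k)\subseteq G\subseteq\GG$ is topologically simple.
\end{proposition}
\begin{proof}
Let $N$ be a non-trivial closed normal subgroup of $G$. It contains $\Tame(\k)$, by Proposition~\ref{Prop:Tame}. Let $f\in G$, and take $h=T_{v/t}f\tau$ as in Proposition~\ref{Prop:Iwasawa}. We have $hf^{-1}\in \GG(\k[t])$, and for each $c\in \k^*$,
\[h(c)f^{-1}=T_{v/c}\circ\big(f\tau(c)f^{-1}\big)\in N.\]
As $h(0)$ is affine, it belongs to $N$. In particular $h(0)f^{-1}\in G$, so \eqref{Eq:Limit} gives $h(0)f^{-1}\in N$. Hence $f\in N$.
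\end{proof}

\section{Closed subgroups containing the translations}
In this section, $\k$ is algebraically closed, $V=\k^m$ with $m\ge 2$, and automorphisms are composed as polynomial maps $V\to V$. We write $\theta_p(z)=z+p$, and denote by $\Tra$ the group of translations. Its normaliser is the affine group, since a map that normalises it has constant derivative.

We fix a group $G$ as in Theorem~\ref{Thm:Cartan} \emph{that contains a non-affine element}, and put $L=G\cap\GL(V)$. This algebraic group is primitive. In particular it is irreducible, hence reductive.

\subsection{The linear part}
We use two classical results.
\begin{itemize}
\item[(BB)] A connected unipotent group acting on an irreducible affine variety of positive dimension has no isolated fixed point (Bia\l ynicki-Birula \cite{BB73}; see also \cite{JL09}).
\item[(CKN)] Let $\mathfrak{s}\subseteq\mathfrak{gl}(V)$ be a semisimple Lie algebra acting irreducibly. Suppose that there is a non-zero linear map $B\colon V\to \mathfrak s$ with $B(w)w'=B(w')w$ for all $w,w'\in V$. Then $\mathfrak s=\mathfrak{sl}(V)$, or $\mathfrak s=\mathfrak{sp}(V,\omega)$ for a symplectic form $\omega$.
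\end{itemize}
The second one is part of the classification of irreducible linear Lie algebras with non-zero first prolongation, due to Cartan and Kobayashi--Nagano; see \cite[Theorem 1.1]{FH12}. The other algebras of the list are $\mathfrak{gl}(V)$, $\mathfrak{csp}(V)$ and the isotropy algebras of Hermitian symmetric spaces, which all contain the scalars. The result is stated over $\mathbb C$, and holds over $\k$ because semisimple Lie algebras and their representations are defined over $\overline{\mathbb Q}$.

\begin{lemma}\label{Lem:Linear}
We have $L_0\subseteq L\subseteq \k^*L_0$, where either $L_0=\SL(V)$, or $m\ge 4$ and $L_0=\Spl(V,\omega)$ for a symplectic form $\omega$.
\end{lemma}
\begin{proof}
We first find a non-affine $h\in G$ such that $h\Tra h^{-1}$ consists of affine maps. Take a non-affine $f\in G$. If $h=f$ does not work, there is $w\in V$ such that $g_s=f\theta_{sw}f^{-1}$ is not affine for $s=1$. Let $d$ be a bound for the degrees of the $g_s$, and put
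\[Y=\{g\in G\mid g(0)=0,\ \Jac(g)=1,\ \deg g\le d\}.\]
This is an affine variety, since $\SAut(\A^m)$ is closed in the space of endomorphisms (see \cite[Section 2]{Bla24}). The reductive group $L_1=L\cap \SL(V)$ acts freely on $Y$ by left composition. All orbits are therefore closed, and they are the points of the affine variety $Y/L_1$.

The group $\Tra$ acts on $Y$ by $(p\cdot g)(z)=g(z+p)-g(p)$, and this action descends to $Y/L_1$. The class of the identity is fixed, and lies on the non-constant curve given by $s\mapsto g_s-g_s(0)$. Applying (BB) to an irreducible component containing this curve, we find another fixed point, which is the class of some $h\in Y\setminus L_1$. The map $h$ is not affine. For each $p$, there is $M_p\in L_1$ with $h(z+p)=M_ph(z)+h(p)$, so $h\theta_ph^{-1}$ is affine.

The group $h\Tra h^{-1}\subseteq \Tra\rtimes L$ is commutative, unipotent, simply transitive, and different from $\Tra$. Its Lie algebra thus consists of the vector fields $z\mapsto w+B(w)z$, for $w\in V$, where $B\colon V\to \Lie L$ is linear and non-zero. Commutativity gives $B(w)w'=B(w')w$. Each $B(w)$ is nilpotent, so it lies in the semisimple algebra $\mathfrak s=[\Lie L,\Lie L]$.

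The group $L$ permutes the isotypic components of the $\mathfrak s$-module $V$. By primitivity, $V=V_1\oplus\cdots\oplus V_r$, where the $V_i$ are irreducible and isomorphic, hence faithful. Suppose that $r\ge 2$. For $w\in V_i$ and $w'\in V_j$ with $j\ne i$, we have $B(w)w'=B(w')w\in V_i\cap V_j=0$. This gives $B=0$, a contradiction. So $r=1$, and (CKN) shows that $\mathfrak s=\Lie L_0$ with $L_0$ as in the statement. Finally, $L$ lies in the normaliser $\k^*L_0$ of $L_0$.
\end{proof}

\subsection{Elementary automorphisms}
As in \cite{Edo18}, we obtain elementary automorphisms by degenerating along a torus. Here the torus has to be taken in $L_0$.

\begin{lemma}\label{Lem:Elementary}
If $L_0=\SL(V)$, then $G$ contains all tame automorphisms of Jacobian $1$. If $L_0=\Spl(V,\omega)$, then $G$ contains all tame symplectomorphisms of $\omega$.
\end{lemma}
\begin{proof}
The group $H=\Tra\rtimes L_0$ is generated by additive one-parameter subgroups, and contains all those of $\Tra\rtimes L$. A non-affine $f\in G$ does not normalise the unipotent radical $\Tra$ of $H$, so $fHf^{-1}\not\subseteq H$. Hence $G$ contains the flow of a locally nilpotent vector field $\xi$ of degree $d\ge 2$. We show that $G$ then contains all elementary automorphisms of degree at most $d$.

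Let $\xi_d$ be the part of degree $d$ of $\xi$. There is $p\in V$ with $\xi_d(p)\notin \k p$. Otherwise, $\xi_d(z)=F(z)z$ for a homogeneous polynomial $F\ne0$, and its divergence is $(m+d-1)F\neq 0$, whereas locally nilpotent vector fields have divergence zero. Choose a subspace $U$ containing $p$ but not $\xi_d(p)$, which is a hyperplane if $L_0=\SL(V)$ and is Lagrangian otherwise. In the second case, it suffices that $U$ contains $p$ and a vector $w$ with $\omega(w,p)=0$ and $\omega(w,\xi_d(p))\ne 0$.

After conjugating $\xi$ by an element of $L_0$, we may assume that $U=\{y=0\}$, where the coordinates $(x,y)$ are $(x_1,\ldots,x_{m-1},y_1)$ in the first case and Darboux coordinates in the second. Put $c=m-1$, respectively $c=1$, so that $(x,y)\mapsto(t^{-1}x,t^cy)$ belongs to $L_0$. Writing $\xi=(\xi',\xi'')$ in these coordinates, we put
\[\eta_t=\big(t^{d+c+1}\xi'(t^{-1}x,t^cy),\ t^d\xi''(t^{-1}x,t^cy)\big).\]
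This vector field is polynomial in $t$. Over $\k[t,\frac1t]$, it is a multiple of a conjugate of $\xi$. So it is locally nilpotent over $\k[t]$, and $\exp(\eta_t)\in G$ for $t\ne 0$. As $G$ is closed, it contains
\[\exp(\eta_0)=(x,y+q(x)),\]
where $q(x)=\xi_d''(x,0)$ is non-zero and homogeneous of degree $d$.

Let $Q$ be the set of polynomial maps $q'$ such that $(x,y+q'(x))\in G$. It is a closed additive group, hence a vector space. It is stable under translations, hence under partial derivatives.

In the symplectic case, the derivatives of $q$ of order $d-1$ give unipotent elements of $L$, which are symplectic. So all derivatives of order $d-1$ of $\partial q_i/\partial x_j-\partial q_j/\partial x_i$ vanish. These polynomials are homogeneous of degree $d-1$, so they are zero, and $q$ is the gradient of a homogeneous polynomial of degree $d+1$.

In both cases, $Q$ is stable under the block diagonal subgroup $\GL(U)$ of $L_0$, which acts irreducibly on the homogeneous polynomials in $x$ of a given degree. Hence $Q$ contains all homogeneous polynomials, respectively all homogeneous gradients, of degree $d$. Taking derivatives gives those of smaller degree, as claimed.

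In particular, $G$ contains the flow of $y_1^d\,\partial/\partial x_1$ and the automorphism that adds $x_1^2$ to $y_1$. Conjugating the former by the latter gives the flow of a vector field of degree $2d+1$. We can thus take $d$ arbitrarily large.
\end{proof}

\subsection{Invariance of the symplectic form}
The next lemma is a second application of Proposition~\ref{Prop:Formal}.

\begin{lemma}\label{Lem:Form}
If $L_0=\Spl(V,\omega)$, then $f^*\omega\in\k^*\omega$ for each $f\in G$.
\end{lemma}
\begin{proof}
It suffices to show that every additive one-parameter subgroup $(g_s)$ of $G$ preserves $\omega$. Indeed, $f(\Tra\rtimes L_0)f^{-1}$ then preserves $\omega$. So $f^*\omega$ is invariant under $\Tra\rtimes L_0$, and is a multiple of $\omega$.

Write $m=2n$, and suppose that $g_s^*\omega=\omega+\sum_{j\ge 1}s^j\beta_j$, where the polynomial $2$-forms $\beta_j$ are not all zero. We first construct an automorphism $g$ of Jacobian $1$ over $\k[t,\frac1t]$, with $g(c)\in G$ for $c\in\k^*$, such that
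\begin{equation}\label{Eq:Form}
g^*\omega=\omega'+\beta.
\end{equation}
Here $\omega'\notin\k\omega$ is a constant symplectic form over $\k$, and the coefficients of $\beta$ are polynomials in $t,t^2z_1,\ldots,t^2z_m$ without constant term.

If all $\beta_j$ are constant, we take $g=g_s$ with $s\in\k$, and $\beta=0$. Otherwise, we choose integers $a\ge 1$ and $b\ge 2$ with $\frac ab=\max\frac{\deg\beta_j}{j}$, where $\deg$ is the degree of the coefficients. We take $g=g_{t^a}\circ\theta_{p/t^b}$ with $p\in V$. The homogeneous part $\beta_{j,e}$ of degree $e$ of $\beta_j$ contributes $t^{aj-be}\beta_{j,e}(p+t^bz)$ to the coefficients of $g^*\omega$. We obtain a decomposition \eqref{Eq:Form} with $\beta$ as required and
\[\omega'=\omega+\sum_{aj=be}\beta_{j,e}(p).\]
In both cases, $\omega'$ is a non-constant polynomial function of the parameter $s$ or $p$. As $\Jac(g)=1$, we have $(\omega')^n=\omega^n$, so $\omega'$ is symplectic. Only finitely many multiples of $\omega$ satisfy this equality, so we can choose the parameter such that $\omega'\notin\k\omega$.

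We now use the notation of Section~\ref{Sec:Families} in case (H). The homomorphism $\psi=\psi_{g^*}$ is generic, by Lemma~\ref{Lem:Generic}\eqref{G1}. It sends $\omega$ to
\[\Omega=\sum_i d\psi(x_i)\wedge d\psi(y_i)=\omega'+T_{v/t}(\beta).\]
As $T_{v/t}(t^2z_i)=t(Z_i+v_i)$, the coefficients of $T_{v/t}(\beta)$ lie in $tR$. Written in terms of the $dZ_i$, the form $t^2\Omega$ is thus a closed non-degenerate $2$-form on $R=K[[t,Z]]$, relative to $K[[t]]$. By the formal Darboux theorem, it is the standard form in suitable coordinates vanishing at $Z=0$.

This gives a $K[[t]]$-algebra automorphism $\kappa$ of $\OO$, with affine reduction and with $\kappa(R)=R$, that sends $\Omega$ to $\omega$. Then $\kappa\psi$ is still generic, since genericity does not involve the bracket. Its Jacobian matrix is symplectic, so it is also special. The conclusion of Proposition~\ref{Prop:Formal} therefore holds for $\kappa\psi$, and hence for $\psi$.

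By Lemmas~\ref{Lem:Generic}\eqref{G2} and~\ref{Lem:Inverse}, the latter in case (S), there are $w\in V$ and a tame symplectomorphism $\rho$ over $\k[t,\frac1t]$ such that
\[h=\rho\circ g\circ\theta_{w/t}\]
is an automorphism over $\k[t]$ and $h(0)$ is affine. Lemma~\ref{Lem:Elementary} gives $h(c)\in G$ for $c\ne 0$, so $h(0)\in G$. The linear part of $h(0)$ lies in $\k^*L_0$, whence $h(0)^*\omega\in\k\omega$. On the other hand, $h^*\omega=\omega'+\theta_{w/t}^*\beta$, and the last term vanishes at $t=0$. We get $h(0)^*\omega=\omega'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Cartan}]
The three cases exclude each other, and one of them holds by Lemmas~\ref{Lem:Linear}, \ref{Lem:Elementary} and~\ref{Lem:Form}. In cases \eqref{C2} and \eqref{C3}, the group $G_1$ is normal in $G$, and is topologically simple by Proposition~\ref{Prop:Simple}.

Let $N$ be a non-trivial closed normal subgroup of $G$. The commutators of elements of $N$ with translations lie in $N\cap G_1$. If they are all trivial, then $N\subseteq\Tra\subseteq G_1$, as in the proof of Proposition~\ref{Prop:Tame}. In any case $N\cap G_1$ is not trivial, so it is equal to $G_1$.
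\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Shafarevich}]
We view $\Lie G$ as a Lie algebra of polynomial vector fields \cite{FK18}. In case \eqref{C1}, $G=\Tra\rtimes L$ with $L$ connected and non-trivial, so neither $G$ nor $\Lie G$ is simple. We now consider the two other cases.

Suppose that the Jacobian is not constant on $G$. Its kernel is then a non-trivial proper closed normal subgroup. As $G$ is connected, the Jacobian is non-constant on some irreducible subvariety. In characteristic $0$, its differential is thus non-zero at some point, and by translation at the identity. The kernel of this differential is a non-zero proper ideal of $\Lie G$.

Suppose that the Jacobian is constant. Then $G_1$ is closed of finite index in $G$, so $G=G_1$, which is topologically simple. The algebra $\Lie G$ is contained in the algebra $\mathfrak g$ of polynomial vector fields that are divergence-free, respectively Hamiltonian. Each homogeneous component of $\mathfrak g$ is an irreducible $L_0$-module. As $\Lie G$ is stable under $L_0$ and contains $x_1^d\,\partial/\partial y_1$ for all $d\ge 0$, it is equal to $\mathfrak g$. This is one of the simple Lie algebras of Cartan type.
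\end{proof}

\end{document}
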